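\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Assertion}[equation]{Assertion}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Nij}{\mathcal{N}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Levi}{\operatorname{Levi}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

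\begin{document}

\title[On the Non-Embeddable Locus]
{On the Non-Embeddable Locus\\ of Levi Degenerate Pseudoconvex CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an abstract $\mathcal{C}^\infty$ pseudoconvex CR manifold of dimension $2n-1\ge5$, and let $\Sigma$ be the set of points near which $M$ does not embed in $\C^n$.

Firstly, we prove a theorem of Hartogs type: when $M$ contains no complex hypersurface, $\Sigma$ obeys the local maximum principle of a complex variety of dimension $n-2$.

Secondly, we deduce that each point of $\Sigma$ at which the Levi form is nonzero lies on a complex manifold of dimension $n-2$ contained in $\Sigma$. Thus a pseudoconvex $M^5$ embeds near every such point through which no complex curve passes, without any assumption of finite type. We also deduce that pseudoconvex CR manifolds of finite type embed locally in all dimensions $\ge5$.

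Thirdly, we prove a converse: in a pseudoconvex hypersurface of $\C^n$ with nonzero Levi form, every complex submanifold of dimension $n-2$ is locally the exact non-embeddable locus of a pseudoconvex perturbation flat along it. For $2$-nondegenerate $M^5$ of constant Levi rank $1$, embeddability propagates along the Levi leaves, and it can fail for flat perturbations of the Gaussier-Merker model.
\end{abstract}

\maketitle

\section{\bf Introduction}

The class $\mathfrak{C}_{2,1}$ consists of the $5$-dimensional CR manifolds which are $2$-nondegenerate and of constant Levi rank $1$. Its most symmetric member is the Gaussier-Merker model:
\begin{equation}\label{GM}
\Re w\,=\,\frac{z\overline z+\frac12\,\overline z^2\zeta+\frac12\,z^2\overline\zeta}{1-\zeta\overline\zeta}.
\end{equation}
Foo-Merker-Ta~\cite{FMT} constructed a convergent normal form for the \emph{embedded} real analytic members of this class, and they asked how far Moser's approach can be linked with Cartan's. One difference between the two comes before any computation. Cartan's method applies to every smooth abstract CR structure, while Moser's needs ambient holomorphic coordinates. In this article we study where a Levi degenerate structure can fail to have such coordinates.

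All objects are $\mathcal{C}^\infty$. A \emph{CR manifold} is a manifold $M^{2n-1}$ with an involutive subbundle $T^{0,1}M\subset\C TM$ of rank $n-1$ which meets its conjugate $T^{1,0}M$ only in $0$. It is \emph{pseudoconvex} if its Levi form is everywhere $\ge0$, for a suitable local orientation of $TM/T^cM$. It is \emph{embeddable at $p$} if there are $n$ CR functions near $p$ with independent differentials. Our object is the closed set:
\[
\Sigma\,:=\,\big\{p\in M\colon\ M\text{ is not embeddable at }p\big\}.
\]

Nirenberg~\cite{Ni} showed that $\Sigma$ can be nonempty in dimension $3$, and Jacobowitz-Treves~\cite{JT} did the same for Levi forms of Lorentzian signature. In the positive direction, Kuranishi, Akahori and Webster treated strictly pseudoconvex structures, and Catlin extended their result as follows.

\begin{Theorem}\label{known}
{\rm\cite{Ku,Ak,We,Ca88,Ca94}}
A pseudoconvex CR manifold is embeddable at every point where its Levi form has rank $\ge3$.\qed
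\end{Theorem}

Cho~\cite{Cho} treated pseudoconvex structures of finite type with at most one degenerate eigenvalue, in dimension $\ge7$. None of these results applies in dimension $5$. There the usual homotopy formula does not exist~\cite{NR}, and~\cite{GW} records even the strictly pseudoconvex case as unresolved. None applies, in any dimension, to a general point of Levi rank $0$ or $1$. Such points are our main concern.

Let $K_p\subset T_p^{0,1}M$ be the kernel of the Levi form. For a real function $\varphi$ on $M$, the formula:
\[
H(\varphi)(X)\,:=\,X\overline X\varphi-[X,\overline X]^{1,0}\varphi
\]
defines a Hermitian form on $K_p$. Set:
\[
\ind_p\varphi\,:=\,\rank\Levi_p\,+\,\text{number of positive eigenvalues of }H(\varphi)\text{ on }K_p.
\]

\begin{Theorem}\label{main}
{\bf[Main]}
Let $M^{2n-1}$ be a pseudoconvex CR manifold, $n\ge3$. Let $S\subset M$ be a closed set such that $M\setminus S$ is embeddable at each of its points and contains no germ of complex manifold of dimension $n-1$. If, for some real function $\varphi$ on $M$, the restriction $\varphi\vert_S$ has a local maximum at $p\in S$, and if:
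\[
\ind_p\varphi\,\ge\,2,
\]
then $M$ is embeddable at $p$.
\end{Theorem}

The choice $S=M$, $\varphi=0$ shows that the Levi rank is $\le1$ on $\Sigma$. The principal application is to $S=\Sigma$, when $M$ contains no complex hypersurface. It says that a function of index $\ge2$ never has a local maximum on $\Sigma$. In other words, $\Sigma$ is a local maximum set of the kind studied by S\l odkowski~\cite{Sl}, just as a complex variety of dimension $n-2$ is. Wherever the Levi form does not vanish, $\Sigma$ is in fact a union of complex manifolds.

\begin{Theorem}\label{leaves}
Let $M^{2n-1}$ be pseudoconvex, $n\ge3$. Every $p\in\Sigma$ with $\Levi_p\ne0$ lies on a complex submanifold $\Gamma\subset M$ of dimension $n-2$, and $\Gamma\subset\Sigma$.
\end{Theorem}

Next, we allow the Levi form to vanish. A \emph{formal complex submanifold} of dimension $m$ at $q$ is a real $2m$-dimensional submanifold through $q$ whose tangent spaces are, to infinite order at $q$, complex subspaces of $T^cM$. In formal holomorphic coordinates at $q$, it is a nonsingular formal complex variety lying in $M$. Finite type in the sense of D'Angelo~\cite{DA} excludes it for all $m\ge1$.

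\begin{Theorem}\label{finite}
Let $M^{2n-1}$ be pseudoconvex, $n\ge3$. If $M$ has no formal complex submanifold of dimension $\ge n-2$ at any point, then $\Sigma=\emptyset$. In particular, every pseudoconvex CR manifold of finite type and of dimension $\ge5$ is locally embeddable.
\end{Theorem}

Every submanifold allowed by Theorem~\ref{leaves} does occur.

\begin{Theorem}\label{converse}
Let $M\subset\C^n$ be a pseudoconvex hypersurface, $n\ge3$, let $\Gamma\subset M$ be a complex submanifold of dimension $n-2$, and let $p\in\Gamma$ with $\Levi_p\ne0$. On a neighborhood of $p$ in $M$, there is a pseudoconvex CR structure which agrees with the given one to infinite order along $\Gamma$ and for which $\Sigma=\Gamma$.
\end{Theorem}

In dimension $5$, we obtain statements in which pseudoconvexity is not assumed.

\begin{Corollary}\label{five}
{\bf(1)} Let $M^5$ be any CR manifold, and let $p\in\Sigma$ with $\Levi_p\ne0$. Then $p$ is a limit of points of Levi signature $(1,1)$, or $p$ lies on a complex curve contained in $\Sigma$.

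{\bf(2)} If $M^5\in\mathfrak{C}_{2,1}$ is embeddable at one point of a Levi leaf, it is embeddable at all points of this leaf.

{\bf(3)} There is an $M^5\in\mathfrak{C}_{2,1}$ which agrees with the model~\eqref{GM} to infinite order along a Levi leaf, and which is embeddable at no point of this leaf.
\end{Corollary}

By {\bf(3)}, the vanishing of every invariant in the formal normal form at a point does not give holomorphic coordinates there. Two questions are left open.

\medskip\noindent{\bf Q\textsuperscript{1}}
Inside the set where the Levi form vanishes, can $\Sigma$ be nonempty and contain no complex curve?

\medskip\noindent{\bf Q\textsuperscript{2}}
Does Theorem~\ref{main} remain true when $M\setminus S$ contains complex hypersurfaces?

\medskip
Three comments on the origin of the methods will end this introduction.

\medskip\noindent{\bf A\textsuperscript{1}}
The plan of embedding $M$ by first building an integrable structure on one side of it is Catlin's~\cite{Ca94}. We use his boundary Newlander-Nirenberg theorem~\cite{Ca88}, but not Theorem~\ref{known}.

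\medskip\noindent{\bf A\textsuperscript{2}}
The linear tools are the Carleman estimates of Andreotti-Vesentini and H\"ormander~\cite{AV,Ho}, the change of weight of Donnelly-Fefferman and Berndtsson-Charpentier~\cite{DoF,BC}, and the defining functions of Diederich-Forn\ae ss~\cite{DF77}. We combine them in an iteration whose weight becomes steeper at each step. It needs no subelliptic estimate, which is why no type condition appears in Theorem~\ref{main}.

\medskip\noindent{\bf A\textsuperscript{3}}
Theorem~\ref{leaves} is a nonlinear relative of the Hanges-Treves propagation theorem~\cite{HT}, and it uses Bony's theorem~\cite{Bo}. The proof of Theorem~\ref{finite} is in the spirit of~\cite{DF78}. The examples adapt the integral argument of~\cite{Ni,JT}.

\section{\bf Almost Complex Structures}

A small matrix function $\mu=(\mu_j^a)$ on an open subset of $\C^n$ defines the almost complex structure whose $(0,1)$ vector fields are spanned by:
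\[
L_j\,:=\,\partial_{\overline z_j}+\sum_a\mu_j^a\,\partial_{z_a}\qquad(1\le j\le n).
\]
We declare the $L_j$ to be orthonormal. Let $e^1,\dots,e^n$ be the standard basis of $\C^n$, and let $\iota_j$ be the adjoint of $e^j\wedge$. By a \emph{$q$-form}, we mean a function with values in $\Lambda^q\C^n\otimes\C^n$, the last factor being identified with the span of the $\partial_{z_a}$. Thus $\mu$ is a $1$-form. Introduce:
\[
\db u:=\sum_je^j\wedge L_ju,\qquad
Du:=\sum_je^j\wedge[L_j,u],\qquad
\Nij(\mu):=\sum_{j<k}e^j\wedge e^k\,[L_j,L_k],
\]
where $\db$ acts componentwise, and also acts on scalar functions. The structure is integrable if and only if $\Nij(\mu)=0$. The difference $D-\db$ has order $0$, with coefficients linear in $\nabla\mu$. Bilinearity of the bracket and the Jacobi identity give, with $g:=\Nij(\mu)$:
\begin{equation}\label{alg}
\begin{gathered}
\big\vert\Nij(\mu+v)-g-Dv\big\vert\le C\,\vert v\vert\,\vert\nabla v\vert,\\
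Dg=0,\qquad
\vert D^2v\vert\le C\big(\vert g\vert\,\vert\nabla v\vert+\vert\nabla g\vert\,\vert v\vert\big).
\end{gathered}
\end{equation}

The complex Hessian of a real function $f$ is the Hermitian form on $(0,1)$ vectors:
\[
H(f)(X,X')\,:=\,X\overline{X'}f-[X,\overline{X'}]^{1,0}f.
\]
We write $H(f)(X):=H(f)(X,X)$, and for a $2$-form $u$:
\[
H(f)[u]\,:=\,\sum_{j,k}H(f)(L_j,L_k)\,\big\langle e^j\wedge u,\,e^k\wedge u\big\rangle.
\]
This expression is monotone in the Hermitian form $H(f)$. When $H(f)$ is diagonal with entries $h_j$, it equals:
\begin{equation}\label{diag}
\sum_{\vert I\vert=2}\Big(\sum_{j\notin I}h_j\Big)\vert u_I\vert^2.
\end{equation}
The chain rule reads:
\begin{equation}\label{chain}
H(F\circ f)[u]\,=\,F'(f)\,H(f)[u]+F''(f)\,\vert\db f\wedge u\vert^2.
\end{equation}

\section{\bf One-Sided Fillings and Their Patching}

Near $p\in M$, choose coordinates $(z_1,\dots,z_{n-1},s)$ centered at $p$ in which $T^{0,1}M$ is spanned by:
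\[
\partial_{\overline z_j}+\sum_{k<n}a_j^k\,\partial_{z_k}+b_j\,\partial_s\qquad(j<n),
\]
with $a(0)=b(0)=0$. These fields commute, by involutivity. Put $z_n:=s+iy$, and extend $a,b$ almost analytically in $z_n$, so that their $\partial_{\overline z_n}$-derivatives are flat along $M=\{y=0\}$. The fields:
\[
\partial_{\overline z_j}+\sum_{k<n}a_j^k\,\partial_{z_k}+b_j\,\partial_{z_n}\quad(j<n),\qquad\quad\partial_{\overline z_n},
\]
define an almost complex structure $\mu_\circ$ which induces the given CR structure on $M$. An almost analytic function which vanishes on $M$ is flat along $M$. Hence $\Nij(\mu_\circ)$ is flat along $M$.

On $T^{0,1}M$, the form $H(-y)$ is the Levi form up to a real factor. We orient $s$ so that it is $\ge0$. On $K_p$, the form $H(f)$ depends only on $f\vert_M$, and it is the form used in the Introduction.

\begin{Definition}
A \emph{filling} along an open set $O\subset M$ is an integrable almost complex structure on a neighborhood of $O$ in $\{y\ge0\}$, smooth up to $M$, which has the same Taylor series as $\mu_\circ$ at every point of $O$.
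\end{Definition}

We use two known theorems.

\begin{Theorem}\label{catlin}
{\rm(Catlin~\cite{Ca88})}
Consider an integrable almost complex structure, smooth up to the boundary of a manifold of real dimension $2n$. If the boundary is pseudoconvex near a point, then near this point there are $n$ holomorphic functions, smooth up to the boundary, with independent differentials.\qed
\end{Theorem}

\begin{Theorem}\label{trepreau}
{\rm(Tr\'epreau~\cite{Tr}; see \cite[Ch.~VII, VIII]{BER})}
If a real hypersurface of $\C^n$ contains no germ of complex hypersurface through $q$, then smooth CR functions near $q$ extend holomorphically, and smoothly up to the boundary, to a one-sided neighborhood of $q$ covered by small attached analytic discs.\qed
\end{Theorem}

For a pseudoconvex hypersurface, the continuity principle keeps these discs on the pseudoconvex side.

By Theorem~\ref{catlin}, $M$ is embeddable at $q$ if it has a filling near $q$. The converse also holds. Indeed, the almost analytic extension of a CR embedding is a local diffeomorphism, holomorphic for $\mu_\circ$ to infinite order along $M$, and it pulls the standard structure back to a filling.

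\begin{Lemma}\label{patch}
With $S$ as in Theorem~\ref{main}, every compact subset of $M\setminus S$ lying in the coordinate patch has a neighborhood along which there is a filling.
\end{Lemma}

\proof
Fillings exist locally on $M\setminus S$. By induction on a finite cover, it suffices to start with fillings $J_1,J_2$ along open sets $O_1,O_2\subset M\setminus S$ and compact sets $C_i\subset O_i$, and to produce a filling near $C_1\cup C_2$.

Near a point of $O_1\cap O_2$, take holomorphic coordinates for $J_1$ and for $J_2$ by Theorem~\ref{catlin}. By Theorem~\ref{trepreau}, the identity of $M$ extends to a map $f$ from the side $\{y\ge0\}$, holomorphic from $J_1$ to $J_2$. By boundary uniqueness, these local extensions agree, so that $f$ is defined along all of $O_1\cap O_2$. The Cauchy-Riemann equations determine the normal derivatives of $f$ from $f\vert_M$, and the identity solves these equations to infinite order. Hence $f-\mathrm{id}$ is flat along $M$.

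Take $\chi\in\mathcal{C}_c^\infty(O_1)$ equal to $1$ near $C_1$, regarded as independent of $y$. The map $\widetilde f:=\mathrm{id}+\chi\,(f-\mathrm{id})$ is defined along $O_2$. It differs from the identity by a flat term, so it is a local diffeomorphism of $\{y\ge0\}$ near $O_2$. Then $\widetilde f^*J_2$ is a filling along $O_2$, and it coincides with $J_1$ along the interior of $\{\chi=1\}$. Together, they give the desired filling.
\endproof

\section{\bf Road Map to an Integrable Filling}

To prove Theorem~\ref{main}, we must find a filling near $p$. We will work on a half ball $\Omega$, with a bounded function $\theta$ whose superlevel sets are thin lenses resting on $M$. Thanks to Lemma~\ref{patch}, we may start from a structure which is already integrable where these lenses meet the spherical part of $\partial\Omega$.

The error $g=\Nij(\mu)$ will be measured on the lens $\{\theta>t\}$, with the weight $e^{A(\theta-t)}$ multiplied by a negative power of the distance to $\partial\Omega$. One Newton step makes the error coclosed, up to quadratic terms. By the Jacobi identity it is also closed, apart from quadratic terms and a cutoff term located where $\theta$ is close to $t$. A Carleman estimate then bounds the new error with an exponent larger than $A$, at the price of a factor $CA^2$. Raising $t$ slightly gains much more than this factor.

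So $A$ will tend to infinity while $t$ converges. Only an estimate for $2$-forms is needed, and this accounts for the number $2$ in Theorem~\ref{main}.

\section{\bf Normalizations at the Origin}\label{norm}

From now until the end of Section~\ref{conv}, the hypotheses of Theorem~\ref{main} are in force, with $p=0$.

Extend $\varphi$ to a neighborhood of $0$ in $\C^n$, and replace it by $\varphi-ay+a'y^2-\vert z\vert^4$. For $a$ large, its Hessian has $2$ positive eigenvalues on $T_0^{0,1}M$. For $a'$ larger still, it has $3$ positive eigenvalues on the whole space. Moreover $\varphi<\varphi(0)$ on $S\setminus\{0\}$ near $0$.

After a $\C$-linear change of coordinates, $H(\varphi)$ is diagonal at $0$, with three entries equal to $1$ and all others $\ge-\frac1{2n}$. By~\eqref{diag}, $H(\varphi)[u]\ge\frac12\vert u\vert^2$ at $0$. Henceforth $y$ is merely a defining function of $M$.

Because $H(-y)\ge0$ on $T^{0,1}M$, Taylor's formula gives, for $y\ge0$:
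\begin{equation}\label{taylor}
H(-y)(X)\,\ge\,-C\big(y\,\vert X\vert^2+\vert Xy\vert\,\vert X\vert\big).
\end{equation}
Hence $H(-\log y)(X)\ge\frac12\vert X\log y\vert^2-C\vert X\vert^2$. For $b$ small, the function $\sigma':=4b^2-\vert z\vert^2$ satisfies, where it is positive:
\[
H(-\log\sigma')(X)\,\ge\,\vert X\log\sigma'\vert^2+\tfrac1{8b^2}\vert X\vert^2.
\]
Fix $b$ small and replace $y$ by $y\sigma'$. Then $H(-\log y)(X)\ge\vert X\vert^2+\frac14\vert X\log y\vert^2$. Set:
\[
\B:=\{\vert z\vert<b\},\quad
\Omega:=\B\cap\{y>0\},\quad
\sigma:=b^2-\vert z\vert^2,\quad
r:=y\sigma,\quad
\lambda:=-\log r.
\]
We may assume $y\le1$, $\sigma\le1$ and, after subtracting a constant, $\varphi\le0$ on $\overline\Omega$.

The first two derivatives of $\log y$ are ${\rm O}(y^{-2})$. So there is $\eta>0$ such that every structure $\mu$ with $\sum_{j\le2}\vert\nabla^j(\mu-\mu_\circ)\vert\le2\eta y^2$ satisfies on $\Omega$:
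\begin{equation}\label{pos}
H(-\log y)(X)\ge\tfrac18\big(\vert X\vert^2+\vert X\log y\vert^2\big),\qquad
H(\vert z\vert^2)\ge0,\qquad
H(\varphi)[u]\ge0.
\end{equation}

Next, choose $\tau>0$ with $\varphi<\varphi(0)-\tau$ on $S\cap\partial\B$, and put:
\[
M_\tau\,:=\,M\cap\overline\B\cap\{\varphi\ge\varphi(0)-\tau\}.
\]
Lemma~\ref{patch} provides a filling near $M_\tau\cap\partial\B$. Its difference with $\mu_\circ$ is flat. Cutting off this difference, first along $M$ and then at a small value of $y$, we get a structure $\mu_0$, smooth on $\overline\Omega$, with three properties:
\begin{itemize}
\item $\mu_0-\mu_\circ$ is flat along $M$;
\item $\sum_{j\le2}\vert\nabla^j(\mu_0-\mu_\circ)\vert\le\eta y^2$;
\item $\Nij(\mu_0)=0$ on a neighborhood of $M_\tau\cap\partial\B$ in $\overline\Omega$.
\end{itemize}
Fix a smooth $\xi\colon\overline\Omega\to[0,1]$, equal to $1$ near $M_\tau$, whose support misses $\partial\B\cap\supp\Nij(\mu_0)$. On $\supp\xi$, both $\Nij(\mu_0)$ and its derivatives are ${\rm O}(r^k)$ for every $k$.

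Lastly, with a large parameter $T$, introduce:
\[
\theta\,:=\,\exp\big(\varphi-T\,y^{1/8}\big)\,\in\,(0,1],
\]
and fix numbers:
\[
t_*:=e^{\varphi(0)-\tau}\,<\,t_-\,<\,t_+\,<\,e^{\varphi(0)}=\theta(0).
\]
As $T\to\infty$, the set $\{\theta\ge t_*\}$ shrinks to $M_\tau$. We take $T$ so large that $\xi=1$ on it.

\begin{Definition}
A smooth $\mu$ on $\Omega$ is \emph{admissible} if $\mu-\mu_0$ has compact support in $\Omega$ and $\sum_{j\le2}\vert\nabla^j(\mu-\mu_0)\vert\le\eta r^2$.
\end{Definition}

Below, the constants $c,C,C_j$ are \emph{independent of $T$, of the admissible $\mu$, and of the parameters $A,t,\ell,\beta,R,\varepsilon$} to be introduced. With the operator $\db$ of $\mu_0$, set:
\[
\vert u\vert_*^2\,:=\,\vert u\vert^2+\vert\db\log y\wedge u\vert^2+\vert\db\log\sigma\wedge u\vert^2.
\]
Any other admissible $\mu$ gives a uniformly equivalent norm, and $\vert u\vert_*\le C\vert u\vert/r$.

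\begin{Lemma}\label{facts}
For admissible $\mu$, for $2$-forms $u$, and for $j\ge1$:
\begin{gather*}
H(\lambda)[u]\ge c\,\vert u\vert_*^2,\qquad\quad
H(\theta)[u]\ge\vert\db\theta\wedge u\vert^2,\\
\vert\db\lambda\wedge u\vert+\vert\db\theta\wedge u\vert\le C\vert u\vert_*,\qquad\quad
\vert\nabla^j\lambda\vert+\vert\nabla^j\theta\vert\le C_j\,r^{-j}.
\end{gather*}
Moreover, $\vert\Nij(\mu)\vert+\vert\nabla\Nij(\mu)\vert\le Cr^2$ on $\supp\xi$.
\end{Lemma}

\proof
The first inequality follows from~\eqref{pos} and~\eqref{chain}, because $\sum_j\vert e^j\wedge u\vert^2=(n-2)\vert u\vert^2$ and $n\ge3$. Also by~\eqref{pos}, $H(-y^{1/8})\ge0$. Hence $H(\log\theta)[u]\ge0$, and~\eqref{chain} gives the second inequality, since $\theta\le1$. The next two hold uniformly in $T$ because $x^je^{-x}$ is bounded for $x=Ty^{1/8}\ge0$. The last one follows from admissibility and from the choice of $\xi$.
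\endproof

\section{\bf Weighted Estimates}

Fix an admissible $\mu$. For a smooth real function $\Phi$ on $\Omega$, set:
\[
\Vert u\Vert_\Phi^2:=\int_\Omega\vert u\vert^2e^{2\Phi},\qquad\quad
\delta_\Phi u:=-e^{-2\Phi}\sum_j\iota_j\,\overline L_j\big(e^{2\Phi}u\big).
\]
The operator $\delta_\Phi$ differs from the formal adjoint $\db^*$ by a term of order $0$ which is bounded independently of $\Phi$. Its coefficients contain no derivative of $\mu$. Its square involves only the brackets $[\overline L_j,\overline L_k]$, whence:
\begin{equation}\label{deltasq}
\vert\delta_\Phi^2u\vert\,\le\,C\,\vert\Nij(\mu)\vert\,\big(\vert\nabla u\vert+\vert\nabla\Phi\vert\,\vert u\vert\big).
\end{equation}

\begin{Lemma}\label{basic}
For all smooth real $\Phi,\psi$ and all $2$-forms $u\in\mathcal{C}_c^\infty(\Omega)$, with norms $\Vert\cdot\Vert_{\Phi+\psi}$ on the right:
\[
\int_\Omega H(\Phi-\psi)[u]\,e^{2(\Phi+\psi)}
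\,\le\,
\Vert\db u\Vert^2+\Vert\delta_\Phi u\Vert^2+4\,\Vert\db\psi\wedge u\Vert^2+C\Vert u\Vert^2,
\]
where $C$ does not depend on $\Phi,\psi$.
\end{Lemma}

\proof
Work first with $\Vert\cdot\Vert_\Phi$. The adjoint of $L_j$ is $L_j^*=-\overline L_j-2\,\overline L_j\Phi-\operatorname{div}\overline L_j$, and:
\[
\db\,\db^*+\db^*\db\,=\,\sum_jL_jL_j^*+\sum_{j,k}\iota_k\,e^j\wedge[L_k^*,L_j].
\]
Write $[L_j,\overline L_k]=\sum_l\big(p_{jk}^lL_l+q_{jk}^l\overline L_l\big)$. The functions $p,q$ and $\operatorname{div}\overline L_j$ are uniformly bounded in $\mathcal{C}^1$. Expressing $\overline L_l$ by means of $L_l^*$, we find:
\[
[L_k^*,L_j]\,=\,2\,H(\Phi)(L_j,L_k)+\sum_l\big(p_{jk}^lL_l-q_{jk}^lL_l^*\big)+{\rm O}(1).
\]
After an integration by parts in the terms containing $L_l$, the last two contributions are bounded by $C\Vert u\Vert\big(\Vert u\Vert+\sum\Vert L_l^*u\Vert\big)$. Using $\sum\Vert L_j^*u\Vert^2$ to absorb the derivatives, we get:
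\[
2\int_\Omega H(\Phi)[u]\,e^{2\Phi}\,\le\,\Vert\db u\Vert_\Phi^2+2\,\Vert\delta_\Phi u\Vert_\Phi^2+C\Vert u\Vert_\Phi^2.
\]
Now apply this to $e^{2\psi}u$, with $\Phi-\psi$ in place of $\Phi$, and use:
\[
\delta_{\Phi-\psi}(e^{2\psi}u)=e^{2\psi}\delta_\Phi u,\qquad\quad
\db(e^{2\psi}u)=e^{2\psi}\big(\db u+2\,\db\psi\wedge u\big).\qedhere
\]
\endproof

We now specify the weights. Fix a smooth convex $G\colon\R\to\R$ with $G(s)=0$ for $s\le-1$ and $G(s)=s$ for $s\ge1$. Let $\kappa\ge2n+8$ be a large constant, to be chosen in a moment. Consider parameters:
\begin{equation}\label{param}
\begin{gathered}
A\ge\frac1{t_--t_*},\qquad t\ge t_-,\qquad 0\le\beta\le\frac1{4\sqrt A},\qquad R\ge0,\\
\ell(s)=\kappa s+\sum_iG(s-R_i)\quad\text{(at most $A$ terms)}.
\end{gathered}
\end{equation}
Note that $A\ge1$. Define:
\[
\begin{aligned}
\Theta&:=G\big(A(\theta-t)\big),&\qquad
\Phi&:=\ell(\lambda)+4\,G(\lambda-R)+\Theta,\\
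\Psi_0&:=\ell(\lambda)+G(\lambda-R)+\Theta,&\qquad
\Psi&:=\Psi_0+\beta\,\Theta.
\end{aligned}
\]
Abbreviate $\delta:=\delta_\Phi$ and $P:=D\delta+\delta\db$.

\begin{Proposition}\label{linear}
If $\kappa$ is fixed large enough, the following two statements hold.

{\bf(1)} Every $2$-form $u\in\mathcal{C}_c^\infty(\Omega)$ satisfies $\big\Vert\,\vert u\vert_*\big\Vert_\Psi\le\Vert Du\Vert_\Psi+\Vert\delta u\Vert_\Psi$.

{\bf(2)} For every smooth $2$-form $f$ with $\Vert f\Vert_\Phi<\infty$, there is a smooth $2$-form $\omega$ on $\Omega$ with:
\[
P\omega=f,\qquad\quad
\Vert\omega\Vert_\Phi+\Vert\db\omega\Vert_\Phi+\Vert\delta\omega\Vert_\Phi\le C\Vert f\Vert_\Phi.
\]
\end{Proposition}

\proof
Since $0\le G'\le1$, Lemma~\ref{facts} and~\eqref{chain} give $H(\Theta)[u]\ge A^{-1}\vert\db\Theta\wedge u\vert^2$. With $\psi:=\Psi-\Phi=\beta\Theta-3G(\lambda-R)$, it follows that:
\[
\begin{aligned}
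H(\Phi-\psi)[u]&\,\ge\,c\kappa\,\vert u\vert_*^2+(1-\beta)A^{-1}\vert\db\Theta\wedge u\vert^2,\\
4\,\vert\db\psi\wedge u\vert^2&\,\le\,C\vert u\vert_*^2+8\beta^2\,\vert\db\Theta\wedge u\vert^2,
\end{aligned}
\]
with $c,C$ independent of $\kappa$. As $8\beta^2\le\frac1{2A}$ and $D-\db$ is bounded, Lemma~\ref{basic} yields {\bf(1)} for large $\kappa$.

For {\bf(2)}, observe that $D^*-\delta$ and $\delta^*-\db$ are bounded operators of order $0$. Hence $\langle Pu,u'\rangle_\Phi$ is continuous on $\mathcal{C}_c^\infty$ for the norm $\Vert u\Vert_\Phi+\Vert\db u\Vert_\Phi+\Vert\delta u\Vert_\Phi$, and:
\[
\Re\,\langle Pu,u\rangle_\Phi\,\ge\,\tfrac12\big(\Vert\db u\Vert_\Phi^2+\Vert\delta u\Vert_\Phi^2\big)-C\Vert u\Vert_\Phi^2.
\]
By Lemma~\ref{basic} with $\psi=0$, this form is coercive for large $\kappa$. The Lax-Milgram theorem gives a weak solution in the closure of $\mathcal{C}_c^\infty$. It is smooth, because the principal part of $P$ is the scalar elliptic operator $-\sum L_j\overline L_j$.
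\endproof

\section{\bf One Step of Correction}

Write $\Vert\cdot\Vert_m$ for the H\"older norm $\mathcal{C}^{m,1/2}$ on a ball. We need the Schauder estimate in a form which is linear in the high norms of the coefficients.

\begin{Assertion}\label{schauder}
On the unit ball, let $\widehat Pw=f$ be a second order system with smooth coefficients $\mathbf a$, whose principal part is real, scalar and uniformly elliptic. If $\Vert\mathbf a\Vert_0+\Vert f\Vert_0+\Vert w\Vert_{L^2}\le C$, then on any fixed smaller ball:
\[
\Vert w\Vert_{m+2}\,\le\,C_m\big(1+\Vert f\Vert_m+\Vert\mathbf a\Vert_m\big).
\]
\end{Assertion}

\proof
For $m=0$ this is the interior Schauder estimate. For $m\ge1$, apply that estimate to the derivatives of order $m$ of a cutoff $w'$ of $w$. The commutator with the cutoff is controlled by the case $m-1$. The commutators with the derivatives are bounded by the products $\Vert\mathbf a\Vert_i\Vert w'\Vert_{m+2-i}$ with $1\le i\le m$. By interpolation, each product is at most $C\big(\Vert\mathbf a\Vert_m\Vert w'\Vert_2\big)^{i/m}\Vert w'\Vert_{m+2}^{1-i/m}$. Young's inequality concludes.
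\endproof

Fix $c_0\in(0,1)$ so small that each ball $B(x,2c_0r(x))$ lies in $\Omega$, that $r$ varies on it by a factor at most $2$, and that $\theta$ differs from $\theta(x)$ by less than $1/A$ on $B(x,c_0r(x)/A)$ for all $A\ge1$. Define, with H\"older norms on the unit ball:
\[
[f]_m:=\sup_{x\in\Omega}\big\Vert f\big(x+c_0r(x)\,\cdot\,\big)\big\Vert_m,\qquad\quad Q_m(\mu):=1+[\mu]_m.
\]
These are finite for admissible $\mu$. The error is measured by:
\[
\Err(\mu;A,t,\ell)^2\,:=\,\int_{\{\theta>t\}}\vert\Nij(\mu)\vert_*^2\;e^{2\ell(\lambda)+2A(\theta-t)}.
\]

\begin{Proposition}\label{step}
Let $\mu$ be admissible, let $A,t,\beta,\ell$ satisfy~\eqref{param}, and let $\varepsilon>0$ satisfy:
\[
\Err(\mu;A,t,\ell)\le\varepsilon,\qquad\quad A^{2n+4}\,\varepsilon\,Q_{2n+6}(\mu)\le1.
\]
Then there are $R\ge0$ and a $1$-form $v\in\mathcal{C}_c^\infty(\Omega)$ such that, for all $t'\ge t+\frac1A$, $m\ge1$, $j\ge0$:
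\begin{align}
\Err\big(\mu+v;\,(1+\beta)A,\,t',\,\ell+G(\cdot-R)\big)&\,\le\,CA^2e^{-A(t'-t)}\,\varepsilon,\label{s1}\\
[v]_m&\,\le\,C_mA^{m+1}Q_m(\mu),\label{s2}\\
\vert\nabla^jv\vert&\,\le\,C_j\,(A/r)^{j+n}\big(\varepsilon\,Q_{2j+2n+2}(\mu)\,e^{-\ell(\lambda)}\big)^{1/2}.\label{s3}
\end{align}
\end{Proposition}

\proof
\emph{Construction.}
Put $g:=\Nij(\mu)$. On $\{\theta>t\}\subset\supp\xi$, we have $g={\rm O}(r^k)$ for every $k$, because $\mu=\mu_0$ outside a compact set. By dominated convergence, we can fix $R$ so large that:
\begin{equation}\label{R}
\Err\big(\mu;A,t,\ell+4G(\cdot-R)\big)\,\le\,2\varepsilon.
\end{equation}
Let $\chi_0\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\chi:=\chi_0(A(\theta-t))$. Then $\Vert\chi g\Vert_\Phi\le C\varepsilon$. Solve $P\omega=\chi g$ by Proposition~\ref{linear}, and set:
\[
v:=-\delta\omega,\qquad\quad\alpha:=\chi g+Dv=\delta\db\omega.
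\]
Thus:
\begin{equation}\label{energy}
\Vert\omega\Vert_\Phi+\Vert\db\omega\Vert_\Phi+\Vert v\Vert_\Phi\,\le\,C\varepsilon.
\end{equation}
We prove the three estimates for this $v$, and we truncate it at the end.

\smallskip\noindent\emph{Local estimates.}
Let $\rho:=c_0r/A$. Given $x\in\Omega$, rescale $B(x,\rho(x))$ to the unit ball, and mark rescaled functions with a hat. By Lemma~\ref{facts}, both $\widehat\chi$ and $\widehat\Phi-\Phi(x)$ are uniformly bounded in every $\mathcal{C}^m$. The coefficients $\mathbf a$ of the rescaled operator $\widehat P:=\rho(x)^2P$ are polynomials in $\widehat\mu$, its conjugate, their first derivatives, and the derivatives of $\widehat\Phi$. Since $\widehat\mu$ is bounded in $\mathcal{C}^2$:
\[
\Vert\mathbf a\Vert_0+\Vert\Nij(\widehat\mu)\Vert_0\le C,\qquad\quad
\Vert\mathbf a\Vert_{m-1}+\Vert\Nij(\widehat\mu)\Vert_{m-1}\le C_mQ_m(\mu).
\]
The interior $H^2$ estimate, summed over a cover by such balls with bounded overlap, gives:
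\begin{equation}\label{W}
\Vert W\Vert_\Phi\le C\varepsilon,\qquad\text{where}\quad W:=\vert\omega\vert+\rho\,\vert\nabla\omega\vert+\rho^2\vert\nabla^2\omega\vert.
\end{equation}
Also, pointwise:
\begin{equation}\label{W2}
\vert\alpha\vert+\vert\nabla v\vert+\vert\nabla\db\omega\vert+\rho^{-1}\big(\vert v\vert+\vert\db\omega\vert\big)\,\le\,C\rho^{-2}W.
\end{equation}

The function $w:=\widehat\omega/\rho(x)$ solves $\widehat Pw=\widehat\chi\,\Nij(\widehat\mu)$, and:
\[
\Vert w\Vert_{L^2}\le C\rho^{-n-1}\varepsilon\,e^{-\Phi(x)}\le CA^{n+1}\varepsilon\,r^{\kappa-n-1}\le C.
\]
Assertion~\ref{schauder} gives $\Vert w\Vert_2\le C$ and $\Vert w\Vert_{m+1}\le C_mQ_m(\mu)$ on the half ball. Hence $\Vert\widehat v\Vert_m\le C_mQ_m(\mu)$ there. Undoing the dilation by $A$, we get~\eqref{s2}.

On a fixed ball of $\R^{2n}$, Sobolev's inequality and interpolation give:
\[
\Vert f\Vert_{\mathcal{C}^j}^2\,\le\,C_j\,\Vert f\Vert_{L^2}\,\Vert f\Vert_{2j+2n+2}.
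\]
By~\eqref{energy}, $\Vert\widehat v\Vert_{L^2}\le C\rho^{-n}\varepsilon\,e^{-\Phi(x)}$. This proves~\eqref{s3}, even with $e^{-\Phi}$ in place of $e^{-\ell(\lambda)}$. When $\theta(x)\ge t+\frac1A$, the ball lies in $\{\theta>t\}$, and the same interpolation applies to $\widehat g=\rho(x)^{-1}\Nij(\widehat\mu)$. It gives, at $x$:
\[
\vert g\vert+\vert\nabla g\vert\,\le\,C\rho^{-n-1}\big(\varepsilon\,Q_{2n+6}(\mu)\,e^{-\ell(\lambda)-\Theta}\big)^{1/2}.
\]
When $\theta(x)\le t+\frac1A$, we have $\Theta(x)\le1$, and we use the last statement of Lemma~\ref{facts} instead. In view of $e^{-\ell(\lambda)}\le r^{2n+8}$ and of the hypothesis on $\varepsilon$, we conclude:
\begin{equation}\label{point}
\vert g\vert+\vert\nabla g\vert\le Cr^2e^{-\Theta/2}\ \text{ on }\supp\xi,\qquad
\vert v\vert+\vert\nabla v\vert\le Cr^2e^{-\Theta/2}\ \text{ on }\Omega.
\end{equation}

\smallskip\noindent\emph{Gain of exponent.}
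By~\eqref{alg}:
\[
D\alpha=\db\chi\wedge g+D^2v,\qquad\quad\delta\alpha=\delta^2\db\omega.
\]
We have $\vert\db\chi\wedge g\vert\le CA\vert g\vert_*$, and this term is supported where $0\le A(\theta-t)\le1$. By~\eqref{R}, its $\Psi$-norm is at most $CA\varepsilon$. By~\eqref{alg}, \eqref{deltasq}, \eqref{W2} and~\eqref{point}, we have on $\supp\xi$:
\[
\vert D^2v\vert+\vert\delta^2\db\omega\vert\,\le\,C\big(\vert g\vert+\vert\nabla g\vert\big)\rho^{-2}W\,\le\,CA^2e^{-\Theta/2}\,W.
\]
Since $\Psi\le\Phi+\Theta/2$, estimate~\eqref{W} gives:
\[
Z\,:=\,\Vert\xi^2D\alpha\Vert_\Psi+\Vert\xi^2\delta\alpha\Vert_\Psi\,\le\,CA^2\varepsilon.
\]

Next, $\Psi-\Phi+3\lambda$ is bounded above on $\Omega$, although not uniformly in the parameters. So~\eqref{W} and~\eqref{W2} give:
\begin{equation}\label{fin}
\big\Vert\,r^{-1}\vert\alpha\vert+r^{-1}\vert\nabla v\vert+r^{-2}\vert v\vert\,\big\Vert_\Psi\,<\,\infty.
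\end{equation}
The functions $\chi_0(R'-\lambda)$ have compact support in $\Omega$, have gradients bounded by $C/r$, and equal $1$ on any given compact set when $R'$ is large. Thanks to~\eqref{fin}, inserting them and letting $R'\to\infty$ justifies the next two computations. Put:
\[
X:=\big\Vert\xi^2\vert\alpha\vert_*\big\Vert_\Psi,\qquad\quad Y:=\Vert\xi\alpha\Vert_{\Psi_0},
\]
which are both finite.

On $\supp\nabla\xi$, we have $\theta\le t_*\le t-\frac1A$, hence $\Psi=\Psi_0$. Therefore Proposition~\ref{linear}, applied to $\xi^2\alpha$, gives:
\[
X\,\le\,C\,(Z+Y).
\]
To bound $Y$, use $\alpha=\delta\db\omega$ and integrate by parts. Since $\Psi_0\le\min(\Phi,\Psi)$ and $\vert\db\lambda\wedge\alpha\vert\le C\vert\alpha\vert_*$:
\[
Y^2=\Big\langle\db\omega,\ \delta^*\big(\xi^2e^{-6G(\lambda-R)}\alpha\big)\Big\rangle_\Phi
\le C\,\Vert\db\omega\Vert_\Phi\,(Z+X+Y)\le C\varepsilon\,(Z+Y).
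\]
Thus $Y\le C(\varepsilon+Z)$, and so $X\le CA^2\varepsilon$.

On $\{\theta\ge t+\frac1A\}$, we have $\chi=\xi=1$ and:
\[
\Psi=\ell(\lambda)+G(\lambda-R)+(1+\beta)A(\theta-t).
\]
There, by~\eqref{alg} and~\eqref{point}:
\[
\vert\Nij(\mu+v)-\alpha\vert_*\,\le\,Cr^{-1}\vert v\vert\,\vert\nabla v\vert\,\le\,Ce^{-\Theta/2}\vert v\vert.
\]
By~\eqref{energy}, the $\Psi$-norm of $\vert\Nij(\mu+v)\vert_*$ on this set is at most $CA^2\varepsilon$. Replacing $t$ by $t'$ in the weight gives~\eqref{s1}.

\smallskip\noindent\emph{Truncation.}
Replace $v$ by $\chi_0(R'-\lambda)\,v$. Estimates~\eqref{s2} and~\eqref{s3} persist, uniformly in $R'$, by Lemma~\ref{facts}. The change in $\Nij(\mu+v)$ is supported in $\{\lambda\ge R'-1\}$, and its norm $\vert\cdot\vert_*$ is at most $C\big(r^{-1}\vert\nabla v\vert+r^{-2}\vert v\vert\big)$. By~\eqref{fin}, the $\Psi$-norm of this quantity is less than $\varepsilon$ for $R'$ large. So~\eqref{s1} persists too.
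\endproof

\section{\bf Convergence to an Integrable Filling}\label{conv}

\proof[Proof of Theorem~\ref{main}]
For $k\ge k_0$, with $k_0$ large, set:
\[
A_k:=k^{7/4},\qquad
\beta_k:=\frac{A_{k+1}}{A_k}-1,\qquad
\varepsilon_k:=\exp\big(-k^{5/4}\big),\qquad
t_k:=t_-+\sum_{k_0\le i<k}i^{-5/4}.
\]
Then $t_k<t_+$ and $t_{k+1}-t_k\ge1/A_k$. The numerical conditions in~\eqref{param} hold, because $\beta_k\sqrt{A_k}={\rm O}(k^{-1/8})$.

We start from $\mu_{k_0}:=\mu_0$ and $\ell_{k_0}(s):=\kappa s$. By means of Proposition~\ref{step}, we will construct $\mu_{k+1}:=\mu_k+v_k$ and $\ell_{k+1}:=\ell_k+G(\cdot-R_k)$, in such a way that:
\begin{equation}\label{induct}
\mu_k\text{ is admissible},\qquad\quad\Err(\mu_k;A_k,t_k,\ell_k)\le\varepsilon_k.
\end{equation}

As long as the construction proceeds, \eqref{s2} gives $Q_m(\mu_k)\le(k!)^{C_m}$, with $C_m$ independent of $k_0$ and of $T$. Now $\varepsilon_k$ decreases faster than any negative power of $k!$. So the second hypothesis of Proposition~\ref{step} holds when $k_0$ is large, and~\eqref{s3} takes the form:
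\begin{equation}\label{sum}
\vert\nabla^jv_k\vert\,\le\,a_{j,k}\,r^{-j-n}\,e^{-\ell_k(\lambda)/2},\qquad\quad\sum_ka_{j,k}<\infty,
\end{equation}
with numbers $a_{j,k}$ independent of $k_0$ and of $T$. For $j\le2$, the right side is at most $a_{j,k}\,r^2$. Hence $\mu_{k+1}$ is admissible when $k_0$ is large. Finally, by~\eqref{s1}, the next error is at most:
\[
Ck^{7/2}e^{-\sqrt k}\,\varepsilon_k\,\le\,\varepsilon_{k+1},
\]
again when $k_0$ is large. We fix such a $k_0$. It does not depend on $T$.

It remains to obtain~\eqref{induct} for $k=k_0$. The function $r^{-\kappa}\vert\Nij(\mu_0)\vert_*$ is bounded on $\supp\xi$, and the volume of $\{\theta>t_-\}$ tends to $0$ as $T\to\infty$. So it suffices to take $T$ large.

By~\eqref{sum}, the series $\mu_\infty:=\mu_0+\sum v_k$ converges with all derivatives, locally in $\Omega$. For any $k_1>k_0$, the terms with $k<k_1$ have compact support. For the others, $\ell_k(\lambda)\ge\ell_{k_1}(\lambda)\ge(k_1-k_0)\lambda-{\rm const}$. Therefore every derivative of $\mu_\infty-\mu_0$ is ${\rm O}(r^i)$ for every $i$. So $\mu_\infty$ is smooth up to $M\cap\B$, with the same Taylor series as $\mu_\circ$ there.

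By~\eqref{induct}, $\Nij(\mu_\infty)=0$ on $\{\theta>t_+\}$. Since $\theta(0)>t_+$, the structure $\mu_\infty$ is a filling near $0$. Theorem~\ref{catlin} shows that $M$ is embeddable at $p$.
\endproof

From Section~\ref{norm} on, we used only that the extended function has three positive eigenvalues. So the proof also gives the following ambient form, where Hessians are taken with respect to $\mu_\circ$.

\begin{Corollary}\label{ambient}
Let $M^{2n-1}$ be pseudoconvex, $n\ge3$, containing no germ of complex manifold of dimension $n-1$. If the restriction to $\Sigma$ of an ambient real function $f$ has a local maximum at $q\in\Sigma$, then $H(f)$ has at most two positive eigenvalues at $q$.\qed
\end{Corollary}

\section{\bf Propagation Along Complex Submanifolds}

\proof[Proof of Theorem~\ref{leaves}]
Shrink $M$ so that the Levi form vanishes nowhere. Then $M$ contains no complex hypersurface, and Theorem~\ref{main} applies with $S=\Sigma$. In particular, the Levi rank is exactly $1$ on $\Sigma$.

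Choose a Hermitian metric on $T^{0,1}M$. Near $p$, the largest Levi eigenvalue is simple. The orthogonal complement of its eigenspace is a smooth subbundle $E$ of rank $n-2$, and $E_q=K_q$ for $q\in\Sigma$. Let $\mathcal{K}\subset T^cM$ be the real bundle underlying $E\oplus\overline E$.

Suppose that $\varphi\vert_\Sigma$ has a local maximum at $q$. Then so has $e^{a\varphi}\vert_\Sigma$, for all $a>0$. Theorem~\ref{main} gives:
\[
H(\varphi)(X)+a\,\vert X\varphi\vert^2\,\le\,0\qquad(X\in K_q,\ a>0).
\]
Hence $d\varphi(q)$ vanishes on $\mathcal{K}_q$.

Bony's theorem~\cite{Bo} states the following: if a Lipschitz vector field is tangent to every sphere which touches a closed set from outside, at the points of contact, then its integral curves which meet the set stay in it. Taking $\varphi=-\vert x-x_0\vert^2$ in local coordinates, we see that $\Sigma$ is invariant under the local flows of all sections of $\mathcal{K}$. By Sussmann's theorem~\cite{Su}, the orbit $\mathcal{O}$ of $p$ under these flows is an immersed submanifold. It satisfies $\mathcal{O}\subset\Sigma$ and $T\mathcal{O}\supset\mathcal{K}\vert_{\mathcal{O}}$.

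We claim that $\mathcal{K}\vert_{\mathcal{O}}$ is involutive. Let $\varrho$ be a real $1$-form with kernel $T^cM$, and let $\varpi:=d\varrho$. Along $\mathcal{O}$, the bundle $\mathcal{K}$ is the kernel of $\varpi$ on $T^cM$. Take sections $X,X'$ of $\mathcal{K}$ and $Y$ of $T^cM$. Along $\mathcal{O}$, their pairwise brackets lie in $T^cM$, and the identity $d\varpi=0$ reduces to:
\[
\varpi\big([X,X'],Y\big)\,=\,X\varpi(X',Y)-X'\varpi(X,Y)+Y\varpi(X,X').
\]
The first two terms vanish, being derivatives along $\mathcal{O}$ of functions which vanish on $\mathcal{O}$. By polarization, $\varpi(X,X')$ is a linear combination of values of the Levi form on sections of $E$. These are nonnegative functions which vanish on $\mathcal{O}$, so their differentials vanish on $\mathcal{O}$. Thus the third term is zero as well, which proves the claim.

A small piece $\Gamma$ of the leaf of $\mathcal{K}\vert_{\mathcal{O}}$ through $p$ is then a complex manifold of dimension $n-2$ contained in $\Sigma$.
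\endproof

\proof[Proof of Corollary~\ref{five} {\bf(1)} and {\bf(2)}]
Suppose that $\Levi_p\ne0$ and that no nearby point has signature $(1,1)$. Then the Levi form is semidefinite near $p$, with the sign of its trace at $p$, and Theorem~\ref{leaves} gives {\bf(1)}. In the class $\mathfrak{C}_{2,1}$, complex curves are open subsets of Levi leaves. So $\Sigma$ meets each leaf in an open and closed set, which is {\bf(2)}.
\endproof

\section{\bf Formal Complex Submanifolds}

\proof[Proof of Theorem~\ref{finite}]
The hypothesis excludes complex hypersurfaces, so Corollary~\ref{ambient} applies. Suppose $\Sigma\ne\emptyset$. Among the submanifolds $V\subset M$ which contain a nonempty relatively open subset $\Sigma_0$ of $\Sigma$, choose one of least dimension.

A function on $V$ which vanishes on $\Sigma_0$ has zero differential on $\Sigma_0$, since otherwise its zero set would give a smaller $V$. By iteration:
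\begin{equation}\label{flat}
\text{a function on $V$ which vanishes on $\Sigma_0$ is flat at all points of $\Sigma_0$.}
\end{equation}

Put $F_q:=T_q^{0,1}M\cap\C T_qV$. Shrinking $\Sigma_0$ and $V$, we may assume that $\dim F_q$ and $\dim K_q$ are constant on $\Sigma_0$, and that $V$ is cut out in $\C^n$ by independent real functions $h_i$. At $q\in\Sigma_0$, the Hessian of $\sum h_i^2$ is $2\sum\vert Xh_i\vert^2$, whose kernel is $F_q$. Since this function vanishes on $\Sigma_0$, Corollary~\ref{ambient} gives $\dim F_q\ge n-2$. We also know that $\dim K_q\ge n-2$.

Set $E_q:=K_q$ if $V$ is open in $M$, and $E_q:=F_q$ otherwise. These spaces are defined by linear equations of constant rank along $\Sigma_0$. So they extend locally to a subbundle $E\subset\C TV$. By~\eqref{flat}, $E$ lies in $T^{0,1}M$ to infinite order along $\Sigma_0$. We claim that the brackets of sections of $E\oplus\overline E$ lie in $E\oplus\overline E$ at all points of $\Sigma_0$. There are three cases.

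\smallskip\noindent$\bullet$
$V$ is open in $M$. By~\eqref{flat}, the sections of $E\oplus\overline E$ lie in $\C T^cM$, and preserve it under brackets, to infinite order along $\Sigma_0$. By the Jacobi identity, so do their brackets. Hence these brackets lie in $K_q\oplus\overline K_q$ for $q\in\Sigma_0$.

\smallskip\noindent$\bullet$
$V$ is not open and $\dim F_q=n-1$. Then $E\oplus\overline E=\C TV$.

\smallskip\noindent$\bullet$
$\dim F_q=n-2$. If $H(h_j)$ were nonzero on $F_q$, then $\pm h_j+a\sum h_i^2$ would have three positive eigenvalues, for one sign and for large $a$. This contradicts Corollary~\ref{ambient}. So for sections $X,X'$ of $E$, we have at $q\in\Sigma_0$:
\[
0\,=\,H(h_j)(X,X')\,=\,-[X,\overline{X'}]^{1,0}h_j.
\]
Both components of $[X,\overline{X'}]$ are therefore tangent to $V$ at $q$, and this bracket lies in $F_q\oplus\overline F_q$. Also $[X,X']_q\in F_q$, by involutivity of $T^{0,1}M$.

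\smallskip
By~\eqref{flat} once more, $E\oplus\overline E$ is involutive to infinite order at any $q\in\Sigma_0$. The formal Frobenius theorem and Borel's theorem give a submanifold of $V$ through $q$ which is an integral manifold to infinite order at $q$. It is a formal complex submanifold of dimension $\ge n-2$, contrary to the hypothesis.
\endproof

\section{\bf Non-Embeddable Structures Along a Given Complex Submanifold}

For large $j$, consider the disjoint discs $\Delta_j:=\{\vert w-i\,2^{-j}\vert\le2^{-j-2}\}$. Take nonzero smooth functions $f_j\ge0$ supported in $\Delta_j$, and put:
\[
f(w)\,:=\,\sum_jc_j\,f_j(w),
\]
with constants $c_j>0$ which decrease as rapidly as needed. The following is Nirenberg's argument, in the form we use.

\begin{Lemma}\label{nirenberg}
Let $N^3\subset\C^2$ have the equation $\Im w=F(z,s)$, where $s=\Re w$ and $F=\vert z\vert^2+c\,s^2+{\rm O}(3)$ with $c\in\R$. If two smooth functions $u,U$ on $N^3$ satisfy near $0$:
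\[
du\wedge dz\wedge dw\,=\,U\,\frac{f(w)}z\;d\overline w\wedge dz\wedge dw,
\]
then $U(0)=0$.
\end{Lemma}

\proof
The function $F(\cdot,s)$ is strictly convex, with minimum $m(s)={\rm O}(s^2)$. For small $w$ with $\Im w>m(\Re w)$, the fiber of $N^3$ above $w$ is a convex curve $\gamma_w$. Put $I(w):=\oint_{\gamma_w}u\,dz$. Integration along the fibers gives:
\[
\partial_{\overline w}I\,=\,\pm f(w)\oint_{\gamma_w}U\,\frac{dz}z.
\]
So $I$ is holomorphic on the connected complement of the discs $\Delta_j$. It tends to $0$ on the curve $\Im w=m(\Re w)$, where $\gamma_w$ shrinks to a point. Hence $I=0$ outside the discs, and for large $j$:
\[
\int_{\Delta_j}f(w)\Big(\oint_{\gamma_w}U\,\frac{dz}z\Big)\,d\overline w\wedge dw\,=\,0.
\]
For $w\in\Delta_j$, the curve $\gamma_w$ winds once around $z=0$. Its length and its distance to $0$ are both comparable to $2^{-j/2}$. The inner integral therefore tends uniformly to $2\pi i\,U(0)$ as $j\to\infty$. Since $f\ge0$, we get $U(0)=0$.
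\endproof

\proof[Proof of Theorem~\ref{converse}]
Choose holomorphic coordinates $Z=(z,\zeta,w)\in\C\times\C^{n-2}\times\C$ centered at $p$, with $\Gamma=\{z=w=0\}$ and $T_0M=\{\Im w=0\}$. Write the pseudoconvex side as $\{\varrho<0\}$, where $\varrho=F(z,\zeta,s)-\Im w$. By semidefiniteness, $T\Gamma$ lies in the Levi kernel, so that $F_{z\overline z}(0)>0$. After rescaling $z$ and adding to $w$ a quadratic form in $(z,w)$:
\[
F(z,0,s)\,=\,\vert z\vert^2+s^2+{\rm O}(3).
\]

We first make $M$ strictly pseudoconvex outside $\Gamma$. Set:
\[
\tau:=\log\big(\vert z\vert^2+\vert w\vert^2\big),\qquad
\phi:=a\vert Z\vert^2-\tau^2,\qquad
\widetilde M:=\{\varrho+e^\phi=0\}.
\]
The function $e^\phi$ is smooth and flat along $\Gamma$. Let $X$ be a $(0,1)$ vector tangent to $\widetilde M\setminus\Gamma$. There $\varrho=-e^\phi$ and $X\varrho=-e^\phi X\phi$. So~\eqref{taylor} gives, with $C$ independent of $a$:
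\[
H(\varrho)(X)\,\ge\,-e^\phi\big(C\vert X\vert^2+\tfrac12\vert X\phi\vert^2\big).
\]
Since $\tau$ is negative and plurisubharmonic:
\[
H(\phi)(X)\ge a\vert X\vert^2-2\vert X\tau\vert^2,\qquad\quad
\vert X\phi\vert^2\ge2\tau^2\vert X\tau\vert^2-a^2\vert Z\vert^2\vert X\vert^2.
\]
Consequently:
\[
e^{-\phi}H(\varrho+e^\phi)(X)\,\ge\,\big(a-C-\tfrac12a^2\vert Z\vert^2\big)\vert X\vert^2+(\tau^2-2)\,\vert X\tau\vert^2,
\]
which is positive near $0$ if $a>C$. We identify $\widetilde M$ with $M$ by means of $(z,\zeta,s)$. The two CR structures then agree to infinite order along $\Gamma$.

On a small compact neighborhood of $0$ in $\widetilde M$, define a new bundle $T^{0,1}$ as the annihilator of:
\begin{equation}\label{forms}
dz,\qquad dw,\qquad d\zeta_1+\frac{f(w)}z\,d\overline w,\qquad d\zeta_2,\ \dots,\ d\zeta_{n-2}.
\end{equation}
On $\widetilde M\cap\{z=0\}$, we have $\vert\Im w\vert\le\frac12\vert\Re w\vert$, because $\Gamma\subset\widetilde M$ and $T_0\widetilde M=\{\Im w=0\}$. So $z\ne0$ on each of the disjoint compact sets $\{w\in\Delta_j\}$. Choose the $c_j$ so small that $f/z$ is smooth and flat on $\{w=0\}$, and that strict pseudoconvexity persists on each of these sets. The exterior derivatives of the forms~\eqref{forms} lie in the ideal generated by $dz$ and $dw$. We have thus defined a pseudoconvex CR structure, strictly pseudoconvex outside $\Gamma$, with the required Taylor series along $\Gamma$.

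Let $u$ be a CR function near $0$. Then $du$ is a combination of the forms~\eqref{forms}. Call $U$ the coefficient of the third one. Lemma~\ref{nirenberg}, applied on the slice $\{\zeta=0\}$, gives $U(0)=0$. So the differentials of CR functions span at most $n-1$ dimensions at $0$, and $p\in\Sigma$.

By Theorem~\ref{main}, $\Sigma\subset\Gamma$. By Theorem~\ref{leaves}, $\Sigma$ contains a complex manifold of dimension $n-2$ through $p$. Hence $\Sigma=\Gamma$ near $p$.
\endproof

\section{\bf A Non-Embeddable Perturbation of the Gaussier-Merker Model}

\proof[Proof of Corollary~\ref{five} {\bf(3)}]
On $\C_z\times\R_s\times\{\vert\zeta\vert<1\}$, put $w:=s+i\vert z\vert^2$ and $L_0:=\partial_{\overline z}-iz\,\partial_s$. Let $T^{0,1}$ be spanned by the two commuting fields:
\[
\partial_{\overline\zeta}\qquad\text{and}\qquad L:=L_0+\zeta\,\overline L_0+f(w)\,\partial_\zeta.
\]
Then $\C T^cM$ is spanned by $L_0,\overline L_0,\partial_\zeta,\partial_{\overline\zeta}$, and:
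\[
[L,\overline L]\equiv2i\,(1-\vert\zeta\vert^2)\,\partial_s\ \ {\rm mod}\ \C T^cM,\qquad\quad
[\partial_{\overline\zeta},\overline L]=L_0.
\]
So the Levi rank is $1$, with kernel spanned by $\partial_{\overline\zeta}$. The structure is $2$-nondegenerate, because $L_0$ is not a combination of $\overline L,\partial_\zeta,\partial_{\overline\zeta}$.

When $f=0$, the three functions:
\[
z':=z-\zeta\overline z,\qquad\quad\zeta':=\zeta,\qquad\quad w':=-iw-\zeta\overline z^2
\]
are CR. They embed the manifold as the model~\eqref{GM}, since $\Re w'=\Re(\overline zz')$ and $z=(z'+\zeta\overline{z'})/(1-\vert\zeta\vert^2)$. Our function $f(w)$ is flat along the Levi leaf $\{z=s=0\}$.

Let $u$ be a CR function near $0$ for the perturbed structure. On the slice $\{\zeta=0\}$, modulo $dz$ and $dw$, we have:
\[
du\equiv(L_0u)\,d\overline z=-f\,u_\zeta\,d\overline z,\qquad\quad d\overline w\equiv-2iz\,d\overline z.
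\]
Lemma~\ref{nirenberg} applies with $U=u_\zeta/2i$ and gives $u_\zeta(0)=0$. Since also $u_{\overline\zeta}=0$, no CR map is an immersion at $0$. So $0\in\Sigma$, and by part {\bf(2)} the whole leaf lies in $\Sigma$.
\endproof

\begin{thebibliography}{99}
\footnotesize

\bibitem{Ak} Akahori, T.: \emph{A new approach to the local embedding theorem of CR-structures for $n\ge4$}, Mem. Amer. Math. Soc. {\bf67} (1987), no.~366.

\bibitem{AV} Andreotti, A.; Vesentini, E.: \emph{Carleman estimates for the Laplace-Beltrami equation on complex manifolds}, Publ. Math. IH\'ES {\bf25} (1965), 81--130.

\bibitem{BER} Baouendi, M.S.; Ebenfelt, P.; Rothschild, L.P.: \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem{BC} Berndtsson, B.; Charpentier, P.: \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. {\bf235} (2000), 1--10.

\bibitem{Bo} Bony, J.-M.: \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier {\bf19} (1969), 277--304.

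\bibitem{Ca88} Catlin, D.: \emph{A Newlander-Nirenberg theorem for manifolds with boundary}, Michigan Math. J. {\bf35} (1988), 233--240.

\bibitem{Ca94} Catlin, D.: \emph{Sufficient conditions for the extension of CR structures}, J. Geom. Anal. {\bf4} (1994), 467--538.

\bibitem{Cho} Cho, S.: \emph{Embedding of pseudoconvex CR manifolds of Levi-forms with one degenerate eigenvalue}, Pacific J. Math. {\bf207} (2002), 311--344.

\bibitem{DA} D'Angelo, J.P.: \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. {\bf115} (1982), 615--637.

\bibitem{DF77} Diederich, K.; Forn\ae ss, J.E.: \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. {\bf39} (1977), 129--141.

\bibitem{DF78} Diederich, K.; Forn\ae ss, J.E.: \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. {\bf107} (1978), 371--384.

\bibitem{DoF} Donnelly, H.; Fefferman, C.: \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. {\bf118} (1983), 593--618.

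\bibitem{FMT} Foo, W.-G.; Merker, J.; Ta, T.-A.: \emph{On convergent Poincar\'e-Moser reduction for Levi degenerate embedded $5$-dimensional CR manifolds}, arXiv:2003.01952.

\bibitem{GW} Gong, X.; Webster, S.M.: \emph{Regularity in the local CR embedding problem}, J. Geom. Anal. {\bf22} (2012), 261--293; arXiv:0911.4550.

\bibitem{HT} Hanges, N.; Treves, F.: \emph{Propagation of holomorphic extendability of CR functions}, Math. Ann. {\bf263} (1983), 157--177.

\bibitem{Ho} H\"ormander, L.: \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. {\bf113} (1965), 89--152.

\bibitem{JT} Jacobowitz, H.; Treves, F.: \emph{Non-realizable CR structures}, Invent. Math. {\bf66} (1982), 231--249.

\bibitem{Ku} Kuranishi, M.: \emph{Strongly pseudoconvex CR structures over small balls, I, II, III}, Ann. of Math. {\bf115} (1982), 451--500; {\bf116} (1982), 1--64, 249--330.

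\bibitem{NR} Nagel, A.; Rosay, J.-P.: \emph{Nonexistence of homotopy formula for $(0,1)$ forms on hypersurfaces in $\C^3$}, Duke Math. J. {\bf58} (1989), 823--827.

\bibitem{Ni} Nirenberg, L.: \emph{On a question of Hans Lewy}, Russian Math. Surveys {\bf29} (1974), 251--262.

\bibitem{Sl} S\l odkowski, Z.: \emph{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. {\bf115} (1986), 105--130.

\bibitem{Su} Sussmann, H.J.: \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. {\bf180} (1973), 171--188.

\bibitem{Tr} Tr\'epreau, J.-M.: \emph{Sur le prolongement holomorphe des fonctions C-R d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent. Math. {\bf83} (1986), 583--592.

\bibitem{We} Webster, S.M.: \emph{On the proof of Kuranishi's embedding theorem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf6} (1989), 183--207.

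\end{thebibliography}

\end{document}
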